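\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{prop}[theorem]{\sc Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal F}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\HU}{\mathcal H^U}
\newcommand{\HL}{\mathcal H^L}
\newcommand{\HP}{\mathcal H^+}
\newcommand{\HM}{\mathcal H^-}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Homogenization without convexity or coercivity]{Stochastic homogenization of viscous HJ equations\\ without convexity or coercivity}
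\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homogenization for viscous Hamilton--Jacobi equations in every dimension $d\ge2$, in environments with a finite range of dependence, for a class of Hamiltonians that need not be convex, coercive or oriented. The class contains the Hamiltonian of every zero-sum differential game with finitely many actions, state-independent velocities and a random running payoff. Hence all these games have a deterministic long-run value once the dynamics is perturbed by a Brownian motion. We also show that the result fails for compact action sets, even in an i.i.d.\ environment.
\end{abstract}

\maketitle

\section{Introduction}

We study the limit as $\eps\to0^+$ of the solutions of the viscous Hamilton--Jacobi (HJ) equation
\begin{equation}\label{eq:HJeps}
\partial_t u^\eps=\eps\Delta u^\eps+H(x/\eps,Du^\eps,\omega)\qquad\text{in }(0,+\infty)\times\R^d,\qquad d\ge2,
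\end{equation}
where $H$ is a stationary Lipschitz Hamiltonian with a finite range of dependence. The model case is
\begin{equation}\label{eq:game}
H(x,p,\omega)=\max_{a\in A}\,\min_{b\in B}\,\big\{f(a,b)\cdot p+\ell(x,a,b,\omega)\big\},
\end{equation}
with $A$ and $B$ finite sets. We prove that \eqref{eq:HJeps} then homogenizes for \emph{every} choice of the velocities $f(a,b)$. The precise statements, which cover a wider class of Hamiltonians, are in Section \ref{sec:results}.\smallskip

For convex and coercive Hamiltonians, stationarity and ergodicity are enough for homogenization, see \cite{Sou,RT} for first order equations and \cite{LS,KRV} for viscous ones. In one space dimension convexity can be dispensed with. Davini \cite{D24} treated quasiconvex Hamiltonians with a degenerate diffusion, Davini \cite{D23} and Kosygina and Yilmaz \cite{KY} treated general superlinear Hamiltonians with a positive diffusion, and Jin \cite{Jin} removed the positivity. In higher dimensions there are counterexamples, both without viscosity \cite{Zil,FS} and with it \cite{FFZ}, and in the viscous case even quasiconvexity does not help \cite{Jin}. As observed in the introduction of \cite{D24}, a general theory for $d\ge2$ therefore requires some mixing of the environment.

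Under a finite range of dependence, the available nonconvex results use one of two kinds of structure. The first is coercivity together with a geometric condition, namely positive homogeneity in the work of Armstrong and Cardaliaguet \cite{AC}, or star-shaped sublevel sets in that of Feldman and Souganidis \cite{FS}. The second is \emph{orientation}: there is a direction $e$ with $f(a,b)\cdot e\ge\delta>0$ for all actions. Garnier and Ziliotto \cite{GZ} proved that oriented percolation games have a limit value, and Davini, Saona and Ziliotto \cite{DSZ} proved homogenization for the corresponding first order equations, which are nonconvex and noncoercive. These two papers are the closest to ours. See also \cite{GV} for one-player percolation games, and \cite{CS} for the $G$-equation, which is convex and noncoercive. Both kinds of structure guarantee that a thin slab of the environment has a small effect on the solution of a suitable auxiliary problem. Without them, a player may be able to hold the state in a small region for the whole duration of the game. Without coercivity, moreover, there is no Lipschitz estimate for $u^\eps$ that is uniform in $\eps$.

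The novelty of this paper is that, in the presence of viscosity, neither kind of structure is needed. A typical example is
\[
H(x,p,\omega)=|p_1|-|p_2|+V(x,\omega)\qquad\text{in dimension }d=2.
\]
The barriers of Feldman, Fermanian and Ziliotto \cite{FFZ} show that homogenization fails for this Hamiltonian for some stationary ergodic $V$. We show that it holds whenever $V$ has a finite range of dependence. Viscosity cannot be dropped from our theorem, as the Hamiltonian $H=V(x,\omega)$ shows. Nor can the finiteness of $A$ and $B$ be relaxed to compactness, see Theorem \ref{thm:counter}. The picture thus parallels that of stochastic games with finitely many states, where the limit value exists for finite action sets \cite{BK} and may not exist for compact ones \cite{Vig}.\smallskip

As in the one-dimensional theory \cite{D24}, the flat parts of the effective Hamiltonian need an argument of their own. We have no correctors at our disposal, and we work instead with an upper and a lower effective Hamiltonian that register all events of polynomially small probability. The proof rests on three facts. First, the gap between the two vanishes at large slopes; here viscosity is essential. Second, a gap can only occur where one of the two functions is locally constant. Third, such a flat part is produced by a trap for one of the players, and a convex set of slopes is attached to this trap. The last two facts yield a maximum principle for the gap, which is then zero by the first.

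Several tools are borrowed. Martingales indexed by slabs are used in \cite{AC,GZ,DSZ}, although a direct use of them gives no concentration here. Our gradient bound is a standard doubling of variables, see \cite{ACl,PP}. The induction on scales with boundedly many defects follows the usual multiscale analysis, see for instance \cite{vDK}. The counting of almost straight paths is related to the absence of directed fractal percolation \cite{Ch}. Independence across concentric annuli is a familiar device in the study of random metrics, see \cite{GM}.

We do not treat random velocities or random diffusion coefficients, and we obtain no rate of convergence in general. The assumption $d\ge2$ enters through the connectedness of the boundary of a convex body.\smallskip

The paper is organized as follows. Section \ref{sec:prelim} contains the statements and the strategy of the proof. Section \ref{sec:large} deals with large slopes and Section \ref{sec:flat} with flat parts. In Section \ref{sec:hom} we analyze traps and prove homogenization. The counterexample is in Section \ref{sec:counter}. Appendix \ref{app:ray} checks our structural assumption on examples, and Appendix \ref{app:PDE} contains the PDE estimates.

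\section{Preliminaries}\label{sec:prelim}

\subsection{Assumptions and statement of the main results}\label{sec:results}
Throughout, $d\ge2$ and $(\Omega,\F,\P)$ is a probability space. We write $B_r(x)$ for the closed ball, and $B_r:=B_r(0)$. The Hamiltonian $H:\R^d\times\R^d\times\Omega\to\R$ is jointly measurable, and $\F(D)$ is the $\sigma$-algebra generated by the variables $H(x,p,\cdot)$ with $x\in D$ and $p\in\R^d$. We assume that, for some $\Lambda\ge1$ and all $x,y,p,q\in\R^d$ and $\omega,\omega'\in\Omega$:
\begin{itemize}
\item[(H1)] $|H(x,p,\omega)-H(y,q,\omega)|\le\Lambda(|x-y|+|p-q|)$;\smallskip
\item[(H2)] $|H(x,p,\omega)-H(y,p,\omega')|\le\Lambda$;\smallskip
\item[(H3)] the law of $H$ is invariant under translations of $x$ by $\Z^d$, and $\F(D)$, $\F(D')$ are independent whenever $\dist(D,D')\ge\Lambda$.
\end{itemize}
We set $G(p):=\EE[H(0,p,\cdot)]$, so that $|H-G|\le\Lambda$. The last assumption only concerns large slopes.
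\begin{itemize}
\item[(H4)] For all $R,\eta>0$ there is $M>0$ with the following property. If $|q|\ge M$ and $|G(q)|\le R$, there are unit vectors $e^+,e^-$ such that, for all $(x,\omega)$, $p\in B_R(q)$ and $s\ge0$,
\[
H(x,p+se^+,\omega)\le H(x,p,\omega)+\eta,\qquad H(x,p+se^-,\omega)\ge H(x,p,\omega)-\eta .
\]
\end{itemize}
We say that \eqref{eq:HJeps} \emph{homogenizes} if there are a Lipschitz function $\ol H:\R^d\to\R$ and a set $\hat\Omega$ of probability $1$ such that, for all $\omega\in\hat\Omega$ and all uniformly continuous $g$, the solutions $u^\eps$ with initial datum $g$ converge, locally uniformly in $[0,+\infty)\times\R^d$, to the viscosity solution of
\begin{equation}\label{eq:eff}
\partial_t\ol u=\ol H(D\ol u),\qquad \ol u(0,\cdot)=g .
\end{equation}

\begin{theorem}\label{thm:games}
Let $H$ be given by \eqref{eq:game}, where $A,B$ are finite and $f:A\times B\to\R^d$ is arbitrary. Assume that $\ell$ is bounded and Lipschitz in $x$, uniformly in $\omega$, and that the field $x\mapsto\ell(x,\cdot,\cdot,\omega)$ is $\Z^d$-stationary with a finite range of dependence. Then \eqref{eq:HJeps} homogenizes.
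\end{theorem}

Consider the zero-sum game with dynamics $dX_s=f(a_s,b_s)\,ds+\sqrt2\,dW_s$ and payoff given by the expectation, with respect to the Brownian motion $W$, of $\frac1T\int_0^T\ell(X_s,a_s,b_s,\omega)\,ds$. By \cite{FlS}, its lower value for $X_0=0$ is $u^{1/T}(1,0)$ with $g=0$. Hence this value converges almost surely to the constant $\ol H(0)$. The upper value is handled by exchanging the players.

Theorem \ref{thm:games} is a special case of the next result, by Proposition \ref{prop:finite}.

\begin{theorem}\label{thm:main}
Let $H$ satisfy (H1)--(H4). Then \eqref{eq:HJeps} homogenizes, $\ol H$ is $\Lambda$-Lipschitz and $|\ol H-G|\le\Lambda$. Moreover, if $g(x)=p\cdot x$, then for all $\eta>0$ and $n\in\N$
\[
\P\big(|u^\eps(1,0)-\ol H(p)|>\eta\big)=O(\eps^n)\qquad\text{as }\eps\to0^+.
\]
\end{theorem}

Condition (H4) is void for coercive Hamiltonians. It holds if $H$ is monotone in one direction of the momentum, hence in the oriented case. It also holds for saddle-shaped Hamiltonians such as $|p'|-|p''|+V(x,\omega)$, with $p=(p',p'')\in\R^k\times\R^{d-k}$, see Proposition \ref{prop:homogeneous}. It cannot be omitted.

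\begin{theorem}\label{thm:counter}
Let $V(x,\omega):=\sum_{z\in\Z^d}\omega_z\,\varrho(x-z)$, where the $\omega_z$ are independent and uniform in $\{-2,2\}$, and $\varrho\ge0$ is smooth and compactly supported with $\sum_z\varrho(\cdot-z)\equiv1$. There is a smooth $G:\R^d\to[-1,1]$, with $(1+|p|)|DG(p)|\le1$, such that for $H=G+V$ and $g=0$
\[
\liminf_{\eps\to0^+}u^\eps(1,0)\le-1\qquad\text{and}\qquad\limsup_{\eps\to0^+}u^\eps(1,0)\ge1\qquad\text{almost surely.}
\]
This Hamiltonian has the form \eqref{eq:game} with $A,B$ compact and $f,\ell$ continuous in $(a,b)$.
\end{theorem}

\subsection{Outline of the proof strategy}\label{sec:outline}
From now on (H1)--(H3) are in force, and $\omega$ is usually omitted. Let $S_t$ be the solution semigroup of $\partial_tu=\Delta u+H(x,Du)$ on Lipschitz functions, and set
\[
w_p(t,x):=S_t[\,y\mapsto p\cdot y\,](x)-p\cdot x .
\]
By comparison and Lemma \ref{lem:grad}, applied to $H(x,p+\cdot)$, we have
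\begin{equation}\label{eq:basic}
\begin{gathered}
|w_p(t,x)-w_p(s,x)-(t-s)G(p)|\le\Lambda|t-s|,\\
|w_p(t,x)-w_q(t,x)|\le\Lambda t|p-q|,\qquad |Dw_p(t,x)|\le\Lambda\sqrt t .
\end{gathered}
\end{equation}
Information travels essentially at speed at most $\kappa:=\sqrt d\,(\Lambda+2)$. Namely, by Lemma \ref{lem:local}, for $\tau$ large,
\begin{equation}\label{eq:local}
g_1\le g_2\ \text{ in }B_{\kappa\tau}(x)\quad\Longrightarrow\quad S_\tau g_1(x)\le S_\tau g_2(x)+1 ,
\end{equation}
provided $g_1-g_2$ is $\tau^{20}$-Lipschitz. This proviso holds in all our applications by Lemma \ref{lem:grad}, and we will not repeat it. In particular,
\begin{equation}\label{eq:plane}
g(y)\le a+q\cdot(y-x)\ \text{ for }y\in B_{\kappa\tau}(x)\quad\Longrightarrow\quad S_\tau g(x)\le a+w_q(\tau,x)+1,
\end{equation}
and similarly from below. Let $\hat w_q(\tau,x)$ be defined like $w_q(\tau,x)$, but for the Hamiltonian $G+\chi\,(H-G)$ with $\chi:=(1-\dist(\cdot,B_{\kappa\tau}(x)))^+$. It is $\F(B_{\kappa\tau+1}(x))$-measurable, and $|\hat w_q-w_q|\le1$ for $\tau$ large, again by Lemma \ref{lem:local}.

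We say that events $E_t$ hold \emph{with overwhelming probability} (w.o.p.) if $1-\P(E_t)=O(t^{-n})$ as $t\to+\infty$, for every $n$. Define
\begin{align*}
\HU(p)&:=\inf\{\lambda: w_p(t,0)\le\lambda t\ \text{ w.o.p.}\},&
\HP(p)&:=\inf\{\lambda:\P(w_p(t,0)\le\lambda t)\to1\},\\
\HL(p)&:=\sup\{\lambda: w_p(t,0)\ge\lambda t\ \text{ w.o.p.}\},&
\HM(p)&:=\sup\{\lambda:\P(w_p(t,0)\ge\lambda t)\to1\}.
\end{align*}
By \eqref{eq:basic} these functions are $\Lambda$-Lipschitz, and
\[
G-\Lambda\le\HL\le\HM\le\HP\le\HU\le G+\Lambda .
\]
Replacing $H$ by $-H(x,-p,\omega)$ preserves each of (H1)--(H4) and turns $w_p$ into $-w_{-p}$. It therefore exchanges the roles of the upper and lower functions. We refer to this as \emph{symmetry}.

For $j\in\N$ and $s\ge1$, let $\Omega_j(s)$ be the event that
\begin{equation}\label{eq:good}
\HL(q)-\frac1j\le\frac{w_q(\tau,x)}\tau\le\HU(q)+\frac1j\qquad\text{whenever }\tau\ge s,\ |x|\le\tau^j,\ |q|\le j .
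\end{equation}
For fixed $j$, it holds w.o.p.\ as $s\to+\infty$. Indeed, by \eqref{eq:basic} it is enough to check the inequalities, with $1/(2j)$ in place of $1/j$, for finitely many $q$, integer $\tau$ and $x\in\Z^d$. Stationarity and a union bound then apply.

The following reduction to linear data is of a well-known type, see \cite{DK,DSZ}.

\begin{prop}\label{prop:reduction}
If $\HL\equiv\HU$, the conclusions of Theorem \ref{thm:main} hold with $\ol H:=\HU$.
\end{prop}

\begin{proof}
Only the convergence for general data needs a proof. Fix $\omega\in\hat\Omega:=\bigcap_j\bigcup_{s\in\N}\Omega_j(s)$. By uniform approximation we may take $g$ Lipschitz. Lemma \ref{lem:grad} gives $|u^\eps-g|\le C(t+\sqrt{\eps t})$. Let $u^*$ be the upper half-relaxed limit of the $u^\eps$, and let $u^*-\zeta$ have a strict local maximum at $(t_0,x_0)$, with $\zeta$ smooth and $t_0>0$. Along a subsequence, $u^\eps-\zeta$ has local maxima at points $(t_\eps,x_\eps)\to(t_0,x_0)$. Apply \eqref{eq:plane} to the unscaled solution at time $t_\eps/\eps-\tau$, with $\tau:=\eps^{-1/2}$ and $q_\eps:=D\zeta(t_\eps,x_\eps)$. This gives
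\[
\tau\,\partial_t\zeta(t_\eps,x_\eps)\le w_{q_\eps}(\tau,x_\eps/\eps)+C .
\]
By \eqref{eq:good}, $\partial_t\zeta\le\ol H(D\zeta)$ at $(t_0,x_0)$. Likewise the lower half-relaxed limit is a supersolution, and we conclude by the comparison principle for \eqref{eq:eff}.
\end{proof}

To prove that $\HL\equiv\HU$, we first show in Section \ref{sec:large} that (H4) implies the following property:
\begin{itemize}
\item[(H$_\infty$)] for all $R,\eta>0$, the set $\{q:\ |G(q)|\le R,\ \HU(q)-\HL(q)\ge\eta\}$ is bounded.
\end{itemize}
This is the only use of (H4). From (H$_\infty$) we derive a large-scale modulus of continuity, which takes the place of the missing Lipschitz estimate. In Section \ref{sec:flat} we prove that $\HU$ is locally constant on $\{\HM<\HU\}$, and $\HL$ on $\{\HL<\HP\}$. In Section \ref{sec:hom} we show that a set of the form $\{\HL\le\nu\}\cap\{\HU\ge\mu\}$, with $\nu<\mu$, has no point of maximal norm. Being compact by (H$_\infty$), it is empty.

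\section{Large slopes}\label{sec:large}

\subsection{Monotone Hamiltonians}
Given a unit vector $e$, we call a Hamiltonian \emph{$e$-monotone} if $s\mapsto H(x,p+se)$ is nonincreasing for all $(x,p)$. This is a weak form of orientation, in which the state is allowed to have no drift at all.

\begin{prop}\label{prop:monotone}
Let $H$ be $e$-monotone for every $\omega$. Then $\HL\equiv\HU$ and, with $C=C(d,\Lambda)$,
\[
\big|\HU(p)-\tau^{-1}\EE[w_p(\tau,0)]\big|\le C\tau^{-1/13}\qquad\text{for all }p\in\R^d,\ \tau\ge1 .
\]
\end{prop}

A single unit slab can change $w_p(t,0)$ by about $\sqrt t$, and about $t$ slabs are relevant, so Azuma's inequality only bounds the fluctuations by $t$. We gain by changing many well-separated slabs at once. Admissible Hamiltonians are defined in Appendix \ref{app:PDE}.

\begin{lemma}\label{lem:ramp}
Let $H_1,H_2$ be admissible and $e$-monotone, with $|H_1-H_2|\le\Lambda$. Assume they agree unless $x\cdot e\in\bigcup_{i=1}^n[a_i,a_i+l]$, where $a_{i+1}-a_i\ge\rho\ge l$. Then the solutions $u_1,u_2$ with zero initial datum satisfy $|u_1-u_2|\le\Lambda l\,(t/\rho+n\rho)$.
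\end{lemma}

\begin{proof}
Let $\theta\in C^{1,1}(\R)$ vanish near $-\infty$ and solve
\[
\theta''=\sum_{i=1}^n\Big(\frac{\Lambda l}{\rho}\1_{(a_i-\rho,a_i)}-\Lambda\1_{(a_i,a_i+l)}\Big).
\]
Then $\theta'\ge0$ and $0\le\theta\le n\Lambda l\rho$. Since the intervals $(a_i-\rho,a_i)$ are disjoint, almost everywhere
\[
\theta''(x\cdot e)+H_1\big(x,Du_2+\theta'(x\cdot e)e\big)\le\theta''(x\cdot e)+H_1(x,Du_2)\le\Lambda l/\rho+H_2(x,Du_2).
\]
So $u_2+\theta(x\cdot e)+\Lambda lt/\rho$ is a supersolution for $H_1$ and lies above $u_1$. Now exchange the indices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:monotone}]
Replacing $H$ by $H(x,p+\cdot)-G(p)$, we assume $p=0$ and $G(0)=0$, and write $w:=w_0$. Since $|w|\le\Lambda t$, only large times matter. Constants depend on $d,\Lambda$ and on the indicated subscripts.\smallskip

\noindent{\bf Step 1.} We claim that, for every $r\ge2$,
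\begin{equation}\label{eq:conc}
\|w(t,0)-\EE[w(t,0)]\|_{L^r(\Omega)}\le C_r\,t^{11/12}.
\end{equation}
Let $m:=\lfloor t^{1/6}\rfloor$. Take a Lipschitz function $\chi:\R\to[0,1]$ equal to $1$ on $[2\Lambda,m-2\Lambda]$ and to $0$ outside $[\Lambda,m-\Lambda]$. By (H3), the random functions
\[
\xi_k(x,p):=\chi(x\cdot e-km)\big(H(x,p)-G(p)\big),\qquad k\in\Z,\quad|k|\le\kappa t/m+2,
\]
are independent. The Hamiltonian $G+\sum_k\xi_k$ is admissible and $e$-monotone, even if the $\xi_k$ come from different realizations, and any two such Hamiltonians differ by at most $\Lambda$. Let $\tilde w$ be the value at $(t,0)$ of the corresponding solution with zero datum. On $B_{\kappa t}$, this Hamiltonian agrees with the one obtained from $H$ by applying the cutoff only in those slabs $\{|x\cdot e-km|\le2\Lambda\}$ that meet $B_{\kappa t}$. There are at most $Ct/m$ of them. Lemma \ref{lem:local} and Lemma \ref{lem:ramp}, with $l=4\Lambda$ and $\rho=\sqrt m$, give
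\[
|w(t,0)-\tilde w|\le Ct/\sqrt m\le Ct^{11/12}.
\]

Split the indices $k$ into the $m$ residue classes modulo $m$. Each has at most $Ct/m^2$ elements. Fix a class $i$ and freeze the variables in the other classes, so that $\tilde w=F(\xi)$ is a function of the variables in class $i$. By Lemma \ref{lem:ramp} with $l=m$ and $\rho=m^2$,
\[
|F(\xi)-F(\xi')|\le\Lambda t/m+\Lambda m^3\,\#\{k:\xi_k\ne\xi_k'\}.
\]
Hence $F$ is within $\Lambda t/m$ of $\inf_{\xi'}\big(F(\xi')+\Lambda m^3\#\{k:\xi_k\ne\xi'_k\}\big)$, a function with differences bounded by $\Lambda m^3$. Let $\EE_i$ denote integration in the variables of class $i$. McDiarmid's inequality yields
\[
\|\tilde w-\EE_i\tilde w\|_{L^r}\le C_r\big(t/m+m^3\sqrt{t/m^2}\,\big)\le C_r\,t^{5/6}.
\]
Now reveal the classes one at a time. The $i$-th martingale increment of $\tilde w$ is a conditional expectation of $\tilde w-\EE_i\tilde w$. By Burkholder's inequality, $\|\tilde w-\EE\tilde w\|_{L^r}\le C_r\sqrt m\,t^{5/6}$. This proves \eqref{eq:conc}.\smallskip

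\noindent{\bf Step 2.} Set $h(t):=\EE[w(t,0)]/t$. Let $\tau^2\le t\le\tau^4$ and $D:=\max_{B_{\kappa t}}|w(\tau,\cdot)-\tau h(\tau)|$. By stationarity, \eqref{eq:basic} and \eqref{eq:conc} with $r=r(d)$ large,
\[
\EE[D]\le C\sqrt\tau+C_r\,t^{d/r}\tau^{11/12}\le C\tau^{12/13}.
\]
Let $n:=\lfloor t/\tau\rfloor$. Applying \eqref{eq:plane} and its lower counterpart $n$ times, with $q=0$, we get $|w(n\tau,0)-n\tau h(\tau)|\le n(D+1)$. Therefore $|h(t)-h(\tau)|\le C\tau^{-1/13}$. Chaining this along $\tau,\tau^2,\tau^4,\dots$ extends the estimate to all $t\ge\tau^2$. So $h$ has a limit, which it approaches at the stated rate. By \eqref{eq:conc} and Markov's inequality, this limit equals both $\HL(0)$ and $\HU(0)$.
\end{proof}

\subsection{The gap at infinity}

\begin{prop}\label{prop:infinity}
Condition (H4) implies (H$_\infty$).
\end{prop}

\begin{proof}
Let $R\ge\Lambda$, $\eta>0$, and let $q,e^\pm$ be as in (H4). Define
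\[
H^\sharp(x,p,\omega):=\min\big\{H(x,p',\omega)+\Lambda|p-p'-se^+|:\ p'\in B_R(q),\ s\ge0\big\}.
\]
Then $H^\sharp$ satisfies (H1)--(H3) and is $e^+$-monotone. Moreover $H\le H^\sharp+\eta$ everywhere, by (H1) and (H4), and $H^\sharp\le H$ when $p\in B_R(q)$. The first inequality gives $w_q\le w_q^\sharp+\eta t$ for all $t$. Let $\tau:=(R/\Lambda)^2$. By \eqref{eq:basic}, $|Dw_q|\le R$ up to time $\tau$, so the second inequality gives $w^\sharp_q(\tau,\cdot)\le w_q(\tau,\cdot)$. Proposition \ref{prop:monotone}, applied to $H^\sharp$, now yields the upper bound in
\begin{equation}\label{eq:sandwich}
\frac{\EE[w_q(\tau,0)]}\tau-C\tau^{-1/13}-\eta\le\HL(q)\le\HU(q)\le\frac{\EE[w_q(\tau,0)]}\tau+C\tau^{-1/13}+\eta .
\end{equation}
The lower bound follows by symmetry. Since $C=C(d,\Lambda)$, we conclude by taking $R$ large and $\eta$ small.
\end{proof}

\subsection{A large-scale modulus of continuity}
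\emph{From here to the end of Section \ref{sec:hom} we assume (H1)--(H3) and (H$_\infty$).}

\begin{prop}\label{prop:modulus}
For all $R,\eta>0$ there are $N$, $j$ and $t_1$ such that, if $t\ge t_1$, $\omega\in\Omega_j(t^{1/5})$ and $g$ is $R$-Lipschitz, then
\[
|S_tg(x)-S_tg(y)|\le N|x-y|+\eta t\qquad\text{for all }x,y\in B_{t^{20}}.
\]
\end{prop}

\begin{proof}
Write $u(s,\cdot):=S_sg$. By Lemma \ref{lem:grad} there is $C_R$ with $|u(s+\tau,\cdot)-u(s,\cdot)|\le C_R\tau$ for $s\ge0$, $\tau\ge1$. By (H$_\infty$) we can choose $N\ge R$ such that
\begin{equation}\label{eq:N}
\HU(q)-\HL(q)\le\eta/4\qquad\text{if }|q|=N\text{ and }|G(q)|\le C_R+\Lambda .
\end{equation}
Take $j\ge\max\{100,N,8/\eta\}$. Let $n:=\lceil t^{3/4}\rceil$, $\tau:=t/n$ and, for $0\le k\le n$,
\[
D_k:=\max\big\{u(k\tau,x)-u(k\tau,y)-N|x-y|:\ x,y\in B_{t^{20}+\kappa(t-k\tau)}\big\}.
\]
Then $D_0=0$. It suffices to prove that $D_{k+1}\le\max\{\eta t/4,\,D_k+3\eta\tau/4\}$ for $t$ large.

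Let $x,y$ realize $D_{k+1}$. If $|x-y|\le t^{1/3}$, Lemma \ref{lem:grad} gives $D_{k+1}\le(R+\Lambda\sqrt t)\,t^{1/3}\le\eta t/4$. Otherwise, set $q:=N(x-y)/|x-y|$ and
\[
a:=\max_{x'\in B_{\kappa\tau}(x)}\big(u(k\tau,x')-q\cdot(x'-x)\big),\qquad
b:=\min_{y'\in B_{\kappa\tau}(y)}\big(u(k\tau,y')-q\cdot(y'-y)\big).
\]
For such $x',y'$ we have $N|x'-y'|\le q\cdot(x'-y')+CN\tau^2t^{-1/3}$. Hence $a-b\le D_k+N|x-y|+o(\tau)$. By \eqref{eq:plane} and the choice of $C_R$,
\[
u((k+1)\tau,x)-u((k+1)\tau,y)\le a-b+\min\{w_q(\tau,x),C_R\tau\}-\max\{w_q(\tau,y),-C_R\tau\}+2 .
\]
If $|G(q)|>C_R+\Lambda$, the minimum does not exceed the maximum, by \eqref{eq:basic}. Otherwise it exceeds it by at most $\eta\tau/2$, by \eqref{eq:good} and \eqref{eq:N}. In both cases $D_{k+1}\le D_k+3\eta\tau/4$.
\end{proof}

\section{The flat parts}\label{sec:flat}

\subsection{A finite-size criterion}
The next lemma propagates an upper bound from one scale to all larger ones. Rare defects are neutralized by switching, near them, to a slope at which the bound is already known.

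\begin{lemma}\label{lem:criterion}
Let $p\ne q$ and $\mu>\HU(q)$. Let $[p,q]$ be the segment with endpoints $p,q$, and set
\[
\pi(\tau,\lambda):=\P\big(w_{p'}(\tau,x)>\lambda\tau\ \text{ for some }p'\in[p,q],\ x\in[0,1]^d\big).
\]
If $\pi(\tau,\mu)\le\tau^{-n_0}$ for arbitrarily large values of $\tau$, where $n_0:=18d+2$, then $\HU(p)\le\mu$.
\end{lemma}

\begin{proof}
We claim that, for $\tau$ large, $\lambda\in[\mu,\mu+1]$ and $\tau^3\le T\le\tau^9$,
\begin{equation}\label{eq:recursion}
\pi(T,\lambda+C/\tau)\le\big(CT^d\,\pi(\tau,\lambda)\big)^{36}+\epsilon(\tau),
\end{equation}
where $\epsilon(\tau)$ decays faster than any power, and $C,\epsilon$ do not depend on $\lambda,T$.

Call $z\in\Z^d\cap B_{2\kappa T}$ \emph{bad} if $\hat w_{p'}(\tau,x)>\lambda\tau+1$ for some $p'\in[p,q]$ and $x\in z+[0,1]^d$. This has probability at most $\pi(\tau,\lambda)$, and points at mutual distances at least $3\kappa\tau$ are bad independently. The first term in \eqref{eq:recursion} bounds the probability that $36$ such bad points exist. If they do not, the unit cubes of all bad points are covered by at most $35$ balls of radius $4\kappa\tau$. By \eqref{eq:good}, outside a further event of probability $\epsilon(\tau)$ we also have $w_q(\tau,\cdot)\le\mu\tau$ in $B_{2\kappa T}$.

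Assume both properties. Let $e:=(q-p)/|q-p|$ and let $E\subset\R$ be the image of those balls under $x\mapsto x\cdot e$. Define $\theta$ by $\theta(0)=0$ and $\theta'=(1-\tau^{-2}\dist(\cdot,E))^+$, with $\theta\equiv0$ if $E$ is empty. Then $|\theta|\le C\tau^2$. For $p'\in[p,q]$ set
\[
\varphi(x):=p'\cdot x+|q-p'|\,\theta(x\cdot e).
\]
The gradient of $\varphi$ takes values in $[p,q]$, equals $q$ on the balls, and is $C\tau^{-2}$-Lipschitz. So $w_{D\varphi(x)}(\tau,x)\le\lambda\tau+2$ for all $x\in B_{3\kappa T/2}$, and \eqref{eq:plane} gives $S_\tau\varphi\le\varphi+\lambda\tau+C$ there. We iterate this $\lfloor T/\tau\rfloor$ times by means of \eqref{eq:local}, and use \eqref{eq:basic} for the remaining time. The result is $w_{p'}(T,\cdot)\le\lambda T+CT/\tau+C\tau^2$ in $[0,1]^d$. This proves \eqref{eq:recursion}.

Take $\tau_0$ large with $\pi(\tau_0,\mu)\le\tau_0^{-n_0}$, and set $\mu_0:=\mu$, $\tau_{k+1}:=\tau_k^3$, $\mu_{k+1}:=\mu_k+C/\tau_k$. If $\pi(\tau_k,\mu_k)\le\tau_k^{-n}$ for some $n\ge n_0$, then \eqref{eq:recursion} gives
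\begin{equation}\label{eq:boot}
\pi(T,\mu_{k+1})\le\tau_k^{-18n}+\epsilon(\tau_k)\le T^{-2n}+\epsilon(\tau_k)\qquad\text{for }\tau_{k+1}\le T\le\tau_{k+2}.
\end{equation}
By induction, $\pi(\tau_k,\mu_k)\le\tau_k^{-n_0}$ for all $k$. By \eqref{eq:boot} again, if this bound holds with an exponent $n\ge n_0$ for all large $k$, it holds with exponent $3n/2$ for all large $k$. A last use of \eqref{eq:boot} shows that $\pi(T,\mu+2C/\tau_0)$ decays faster than any power of $T$. Hence $\HU(p)\le\mu+2C/\tau_0$, and $\tau_0$ can be taken arbitrarily large.
\end{proof}

\subsection{Almost straight paths}

\begin{lemma}\label{lem:paths}
Let $0<|v|\le\kappa$ and $\beta,\delta\in(0,1)$. There are $c>0$ and $n_1$ with the following property. Let $(E_z)_{z\in\R^d}$ be events of probability at least $\beta$, which are independent for points at mutual distances at least $3\kappa$. Let $\mathcal A$ be the union of the balls $B_\delta(z)$ for which $E_z$ occurs. If $n\ge n_1$, then outside an event of probability $e^{-cn}$ every sequence $0=x_0,x_1,\dots,x_n$ with $|x_{k+1}-x_k|\le\kappa$ satisfies
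\[
\sum_{k=0}^{n-1}\big(\1_{\mathcal A}(x_k)+|x_{k+1}-x_k-v|\big)\ge cn .
\]
\end{lemma}

\begin{proof}
Set $y_k:=x_k-kv$. We only need to consider sequences with $\sum|y_{k+1}-y_k|<cn$. Let $z_0:=0$. Let $z_k:=z_{k-1}$ if $|y_k-z_{k-1}|\le\delta$, and otherwise let $z_k$ be a point of $(\delta/\sqrt d)\Z^d$ nearest to $y_k$. The sequence $(z_k)$ changes value at most $2cn/\delta$ times, with jumps of length at most $2\kappa+2$. So at most $e^{\gamma(c)n}$ sequences $(z_k)$ arise, where $\gamma(c)\to0$ as $c\to0$.

Fix one of them. The points $z_k+kv$ are within $\delta$ of the $x_k$, so consecutive ones are at most $2\kappa$ apart. If $c\le|v|/2$ and $n$ is large, the one with $k=n-1$ has norm at least $|v|n/3$. Taking the first exits from the balls $B_{5\kappa i}$, $i\in\N$, we find at least $c_0n$ of them, with $k<n$, at mutual distances at least $3\kappa$. Here $c_0:=|v|/(20\kappa)$. By Hoeffding's inequality, at least $\beta c_0n/2$ of the corresponding events occur, except with probability $e^{-\beta^2c_0n/2}$. Each occurrence gives an index $k$ with $x_k\in\mathcal A$. It remains to choose $c\le\beta c_0/2$ with $c+\gamma(c)\le\beta^2c_0/2$.
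\end{proof}

\subsection{A gap forces a flat part}

\begin{theorem}\label{thm:flat}
The function $\HU$ is locally constant on the open set $\{\HM<\HU\}$. The function $\HL$ is locally constant on the open set $\{\HL<\HP\}$.
\end{theorem}

In the language of games, if $D\HU(p)=v\ne0$, the maximizer can approach the payoff $\HU(p)$ only by moving with velocity close to $v$. He then cannot avoid the regions where the payoff is lower.

\begin{proof}
By symmetry we only prove the first assertion. Since $\HU$ is Lipschitz, it suffices to exclude that it has a gradient $v\ne0$ at a point $p$ with $\HM(p)<\HU(p)=:\lambda$. Translating the momentum, we assume $p=0$ and write $w:=w_0$.\smallskip

\noindent{\bf Step 1: choice of the parameters.} There are $\eta,\beta>0$ such that $\P(w(\tau,0)\le(\lambda-3\eta)\tau)\ge2\beta$ for an unbounded set of values of $\tau$. We only consider large $\tau$ in this set. By Proposition \ref{prop:modulus} and stationarity, there is $\delta\in(0,1)$, independent of $\tau$, such that the events
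\[
E_z:=\big\{\hat w_0(\tau,\cdot)\le(\lambda-\eta)\tau\ \text{ in }B_{\delta\tau}(\tau z)\big\},\qquad z\in\R^d,
\]
have probability at least $\beta$. By (H3) they satisfy the assumptions of Lemma \ref{lem:paths}. Let $c$ and $\mathcal A$ be as in that lemma. By differentiability we can fix $s\in(0,1)$ so small that
\[
(2\kappa+2)s\le\eta\qquad\text{and}\qquad\HU(q)\le\lambda+v\cdot q+cs/8\quad\text{for }|q|\le s .
\]
Fix $j\ge\max\{100,8/(cs)\}$, set $n:=\lceil\tau\rceil$ and $T:=n\tau$, and let $\omega\in\Omega_j(\tau^{1/4})$.\smallskip

\noindent{\bf Step 2: a conical datum.} We claim that
\begin{equation}\label{eq:cone}
S_\tau\big[\,s|\cdot-x-\tau v|\,\big](x)\le(\lambda+cs/2)\tau-1\qquad\text{for all }x\in B_{\kappa T}.
\end{equation}
Let $\varphi(t,y):=s\big(|y-x-(\tau-t)v|^2+\tau^{4/3}\big)^{1/2}$. Then $\partial_t\varphi=v\cdot D\varphi$, $|D\varphi|\le s$, and the second derivatives of $\varphi$ are $O(\tau^{-2/3})$. Let $\sigma:=\tau/\lceil\tau^{2/3}\rceil$. By \eqref{eq:plane} and \eqref{eq:good}, in $B_{\kappa\tau}(x)$ we have
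\[
S_\sigma[\varphi(t,\cdot)]\le\varphi(t,\cdot)+\sigma\big(\lambda+v\cdot D\varphi(t,\cdot)+cs/4\big)+C\le\varphi(t+\sigma,\cdot)+\sigma(\lambda+cs/4)+C' .
\]
Iterating with \eqref{eq:local}, we get $S_\tau[\varphi(0,\cdot)](x)\le(\lambda+cs/4)\tau+C\tau^{2/3}$. This implies \eqref{eq:cone}.\smallskip

\noindent{\bf Step 3: a gain at scale $T$.} For $t\le T$ and $x\in B_{\kappa T}$, set
\[
M(t,x):=\max_{y\in B_{\kappa\tau}(x)}\big(w(t,y)-s|y-x-\tau v|\big).
\]
By \eqref{eq:local} and \eqref{eq:cone}, $w(t+\tau,x)\le M(t,x)+(\lambda+cs/2)\tau$. Also $w(t,\cdot)\le M(t,x)+2\kappa s\tau$ in $B_{\kappa\tau}(x)$. So, if $x/\tau\in\mathcal A$, then \eqref{eq:plane} gives
\[
w(t+\tau,x)\le M(t,x)+2\kappa s\tau+(\lambda-\eta)\tau+2\le M(t,x)+(\lambda-s)\tau .
\]
In all cases $w(t+\tau,x)\le M(t,x)+(\lambda+cs/2)\tau-s\tau\1_{\mathcal A}(x/\tau)$. Start from $(T,0)$ and apply this $n$ times, each time moving to a maximizing point $y$. Writing the successive points as $\tau x_k$, we obtain
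\[
w(T,0)\le(\lambda+cs/2)T-s\tau\sum_{k=0}^{n-1}\big(\1_{\mathcal A}(x_k)+|x_{k+1}-x_k-v|\big).
\]
By Lemma \ref{lem:paths}, $w(T,0)\le(\lambda-cs/2)T$ outside an event whose probability decays faster than any power of $T$, along our unbounded set of scales.\smallskip

\noindent{\bf Step 4: conclusion.} Let $q$ be a small positive multiple of $-v$, so that $\HU(q)<\lambda$ and $\Lambda|q|\le cs/4$. Pick $\mu<\lambda$ larger than both $\HU(q)$ and $\lambda-cs/8$. By Step 3 and \eqref{eq:basic}, the assumption of Lemma \ref{lem:criterion} holds for the segment $[0,q]$. Hence $\HU(0)\le\mu<\lambda$, a contradiction.
\end{proof}

\section{The homogenization result}\label{sec:hom}

\subsection{Traps}
We first show that a cone which rises near its vertex, and whose slopes have a large enough value of $\HL$, rises forever.

\begin{lemma}\label{lem:forever}
Let $\psi$ be positively $1$-homogeneous and of class $C^2$ in $\R^d\setminus\{0\}$. Assume that $\psi(x)<p\cdot x$ and $\HL(D\psi(x))>\nu$ for all $x\ne0$. There are $j_0$ and $\rho_0$ with the following property. Let $\rho\ge\rho_0$, $r\ge1$, $|x_0|\le\rho^{20}$ and $\Psi:=\psi(\cdot-x_0)$. Let $\omega$ satisfy the lower bounds in the definition of $\Omega_{j_0}(\sqrt\rho)$, and
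\[
S_r\Psi\ge\Psi+\nu r\qquad\text{in }B_\rho(x_0).
\]
Then $\liminf_{t\to+\infty}w_p(t,0,\omega)/t\ge\nu$.
\end{lemma}

\begin{proof}
Set $\sigma(x):=r$ in $B_\rho(x_0)$ and $\sigma(x):=|x-x_0|^{1/2}$ elsewhere. We claim that
\begin{equation}\label{eq:rise}
S_{\sigma(x)}\Psi(x)\ge\Psi(x)+\nu\sigma(x)\qquad\text{for all }x\in\R^d .
\end{equation}
Let $x\notin B_\rho(x_0)$ and $\sigma=\sigma(x)$. If $\rho_0$ is large, then $|x|\le\sigma^{41}$ and $|D^2\Psi|\le C\sigma^{-2}$ in $B_{\kappa\sigma}(x)$. The lower counterpart of \eqref{eq:plane} gives
\[
S_\sigma\Psi(x)\ge\Psi(x)+w_{D\Psi(x)}(\sigma,x)-C\ge\Psi(x)+\big(\HL(D\Psi(x))-1/j_0\big)\sigma-C .
\]
This proves \eqref{eq:rise} for $j_0$ and $\rho_0$ large.

Let $u(t,x):=p\cdot x+w_p(t,x)$. The function $p\cdot x-\Psi(x)$ grows linearly at infinity, whereas $\sigma$ is sublinear. So there is a constant $b$ such that
\begin{equation}\label{eq:lower}
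u(t,x)\ge\Psi(x)+\nu t-b
\end{equation}
whenever $t\le\sigma(x)$. Suppose \eqref{eq:lower} holds in $[0,k]\times\R^d$, and let $\sigma(x)<t\le k+1$. Since $\sigma(x)\ge1$, we have $u(t,x)\ge S_{\sigma(x)}\Psi(x)+\nu(t-\sigma(x))-b$, and \eqref{eq:rise} gives \eqref{eq:lower} at $(t,x)$. By induction on $k$, \eqref{eq:lower} holds everywhere.
\end{proof}

The trap we are going to find sits at an exceptional point of the environment. The next lemma provides, around every point, a scale at which the environment is typical. Let $j>4\kappa$ and $z\in\Z^d$. We call a radius $r$ \emph{$j$-regular at $z$} if, with $\sigma:=r/j^2$,
\[
\hat w_q(\sigma,x)\le\big(\HP(q)+1/j\big)\sigma\qquad\text{whenever }|q|\le j\text{ and }r/j\le|x-z|\le jr .
\]

\begin{lemma}\label{lem:annuli}
Fix $j>4\kappa$. With overwhelming probability as $T\to+\infty$, every $z\in\Z^d\cap B_{2T^2}$ has a $j$-regular radius in $[T^{1/5},T^{1/4}]$.
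\end{lemma}

\begin{proof}
The probability that $r$ is $j$-regular at $z$ does not depend on $z$, and tends to $1$ as $r\to+\infty$. Indeed, by Proposition \ref{prop:modulus} and \eqref{eq:basic}, it is enough to bound $w_q(\sigma,x)$ by $(\HP(q)+1/(2j))\sigma$ for a fixed finite set of slopes and a bounded number of points of $\Z^d$. The definition of $\HP$ then applies.

For $r$ large, this event only depends on the environment in $\{r/(2j)\le|x-z|\le2jr\}$. So the events for large radii of the form $(5j^2)^i$ are independent. At least $c\log T$ such radii lie in $[T^{1/5},T^{1/4}]$, with $c=c(j)>0$. For each $\epsilon>0$ and $T$ large, the probability that none is $j$-regular at $z$ is at most $\epsilon^{c\log T}$. A union bound over $z$ ends the proof.
\end{proof}

\begin{theorem}\label{thm:trap}
Let $\HP(p)<\mu\le\HU(p)$. There is a closed convex set $K\subseteq\R^d$, with $p$ in its interior, such that:
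\begin{itemize}
\item[(i)] $\HU\ge\mu$ on $K$;
\item[(ii)] $\HP\ge\mu$ on $\partial K$;
\item[(iii)] $\min_{\partial K'}\HL\le\HP(p)$ for every compact convex set $K'\subseteq K$ with $p$ in its interior.
\end{itemize}
\end{theorem}

\begin{proof}
{\bf Step 1: definition of $K$.} Let $j>4\kappa$ be an integer. Since $\HU(p)\ge\mu$, the inequality $w_p(T,0)\le(\mu-1/j)T$ does not hold w.o.p. So we can choose $T=T_j$, as large as we wish in terms of $j$, and $\omega_j\in\Omega_j(T^{1/25})$ such that $w_p(T,0,\omega_j)>(\mu-1/j)T$ and the conclusion of Lemma \ref{lem:annuli} holds. We may also require that
\begin{equation}\label{eq:typical}
\liminf_{t\to+\infty}w_p(t,0,\omega_j)/t\le\HP(p),
\end{equation}
since this is true almost surely. We work in the environment $\omega_j$. Set $\mu_j:=\mu-2/j$ and
\[
\Phi_j(x):=p\cdot x+\max_{0\le t\le T}\big(w_p(t,x)-\mu_jt\big).
\]
By \eqref{eq:basic}, the function $\Phi_j(x)-p\cdot x$ is $\Lambda\sqrt T$-Lipschitz with values in $[0,CT]$. It is at least $T/j$ at the origin. Let $x_j$ maximize $\Phi_j(x)-p\cdot x-|x|/\sqrt T$. Then $|x_j|\le T^2$ and $\Phi_j(x_j)-p\cdot x_j\ge T/j$. Let $r_j\in[T^{1/5},T^{1/4}]$ be $j$-regular at a point of $\Z^d$ nearest to $x_j$.

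For $x\in B_{jr_j}(x_j)$ we have $\Phi_j(x)-p\cdot x\ge T/(2j)$, so the maximum defining $\Phi_j(x)$ is attained at a time $t\ge r_j$. For $\sigma\le r_j$, apply $S_\sigma$ to the inequality $\Phi_j(y)\ge p\cdot y+w_p(t-\sigma,y)-\mu_j(t-\sigma)$ and evaluate at $x$. We obtain
\begin{equation}\label{eq:sub}
S_\sigma\Phi_j\ge\Phi_j+\mu_j\sigma\qquad\text{in }B_{jr_j}(x_j),\quad\text{for all }\sigma\le r_j .
\end{equation}
By the choice of $x_j$, the rescaled functions $\varphi_j(y):=\big(\Phi_j(x_j+r_jy)-\Phi_j(x_j)\big)/r_j$ satisfy $\varphi_j(y)\le p\cdot y+|y|/\sqrt{T_j}$. Let $\varphi:\R^d\to[-\infty,+\infty)$ be their upper half-relaxed limit, so that $\varphi(0)=0$. The set
\[
K:=\{q\in\R^d:\ \varphi(y)\le q\cdot y\ \text{ for all }y\in\R^d\}
\]
is closed and convex, and contains $p$.\smallskip

\noindent{\bf Step 2: proof of (i).} Let $\psi\ge\varphi$ be Lipschitz and positively $1$-homogeneous. Then $\varphi_j\le\psi+o(1)$ in $B_\kappa$. By \eqref{eq:local} and \eqref{eq:sub},
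\begin{equation}\label{eq:vertex}
S_{r_j}[\psi(\cdot-x_j)](x_j)\ge(\mu-o(1))\,r_j\qquad\text{as }j\to+\infty .
\end{equation}
If $\psi(y)=q\cdot y$ with $q\in K$, the left-hand side is $w_q(r_j,x_j)$. Since $|x_j|\le r_j^{10}$, \eqref{eq:good} gives $\HU(q)\ge\mu$.\smallskip

\noindent{\bf Step 3: proof of (ii).} Let $q\in\partial K$ and $\epsilon>0$. Some point of $B_\epsilon(q)$ is not in $K$, so there is $y_0\ne0$ with $\varphi(y_0)>q\cdot y_0-\epsilon|y_0|$. On the ball $D:=B_{|y_0|/2}(y_0)$ consider
\[
\zeta(y):=q\cdot y+8\epsilon|y-y_0|^2/|y_0| .
\]
We have $\varphi-\zeta>-\epsilon|y_0|$ at $y_0$. Since $q\in K$, we have $\varphi-\zeta\le-2\epsilon|y_0|$ on $\partial D$. So, along a subsequence, $\varphi_j-\zeta$ attains its maximum over $D$ at points $y_j$ that converge to an interior point of $D$. Set $q_j:=D\zeta(y_j)\in B_{8\epsilon}(q)$, $x:=x_j+r_jy_j$ and $\sigma:=r_j/j^2$. For large $j$,
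\[
\Phi_j(x')\le\Phi_j(x)+q_j\cdot(x'-x)+C\sigma/j^2\qquad\text{for }x'\in B_{\kappa\sigma}(x),
\]
and $x$ lies in the annulus appearing in the definition of $j$-regularity. By \eqref{eq:sub} and \eqref{eq:plane},
\[
\mu_j\sigma\le w_{q_j}(\sigma,x)+C\sigma/j^2+1\le\big(\HP(q_j)+o(1)\big)\sigma .
\]
Thus $\HP(q)\ge\mu-8\Lambda\epsilon$, which proves (ii). In particular $p\notin\partial K$.\smallskip

\noindent{\bf Step 4: proof of (iii).} If (iii) fails for some $K'$, there is $\nu$ with $\HP(p)<\nu<\mu$ and $\HL>\nu$ on $\partial K'$. Approximating $K'$ from the inside, we may assume that $\partial K'$ is smooth with positive curvature, see \cite[Section 3.4]{Sch}. Then $\psi(y):=\min_{q\in K'}q\cdot y$ is smooth away from $0$, with $D\psi\in\partial K'$. It satisfies the assumptions of Lemma \ref{lem:forever}, and $\psi\ge\varphi$.

Let $\Psi_j:=\psi(\cdot-x_j)$. We combine \eqref{eq:vertex} with Proposition \ref{prop:modulus}, applied to $\Psi_j$ with $t=r_j$ and $\eta=(\mu-\nu)/3$. This gives $\delta\in(0,1)$ such that, for all large $j$,
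\[
S_{r_j}\Psi_j\ge\Psi_j+\nu r_j\qquad\text{in }B_{\delta r_j}(x_j).
\]
For large $j$, Lemma \ref{lem:forever} applies to $\omega_j$ with $\rho=\delta r_j$, and its conclusion contradicts \eqref{eq:typical}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
In view of Propositions \ref{prop:reduction} and \ref{prop:infinity}, it remains to prove the following maximum principle.

\begin{theorem}\label{thm:max}
If (H1)--(H3) and (H$_\infty$) hold, then $\HL\equiv\HU$.
\end{theorem}

\begin{proof}
Otherwise there are $\nu<\mu$ for which $Z:=\{\HL\le\nu\}\cap\{\HU\ge\mu\}$ is nonempty. On $Z$ we have $\mu-\Lambda\le G\le\nu+\Lambda$, so $Z$ is compact by (H$_\infty$). Let $p\in Z$ have maximal norm.

If $\HM(p)<\HU(p)$ and $\HL(p)<\HP(p)$, then $\HU$ and $\HL$ are both constant near $p$, by Theorem \ref{thm:flat}. Then $p$ is interior to $Z$, which is impossible. By symmetry we may therefore assume that $\HP(p)=\HL(p)\le\nu$.

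Let $K$ be given by Theorem \ref{thm:trap}, and set $K':=K\cap B_{|p|+1}$. Let $Y$ be the set of minimizers of $\HL$ on $\partial K'$. It is closed and nonempty. By (i) and (iii), $Y\subseteq Z\subseteq B_{|p|}$, and so $Y\subseteq\partial K$. By (ii), $\HL\le\nu<\mu\le\HP$ on $Y$. By Theorem \ref{thm:flat}, $\HL$ is constant near each point of $Y$, so $Y$ is also open in $\partial K'$. Since $d\ge2$, the set $\partial K'$ is connected, hence $\partial K'=Y\subseteq B_{|p|}$. This forces $K'\subseteq B_{|p|}$, which is absurd because $p$ is interior to $K'$.
\end{proof}

\section{A counterexample}\label{sec:counter}

Let $V$ be as in Theorem \ref{thm:counter}, with $\Omega=\{-2,2\}^{\Z^d}$. The Hamiltonians $G+V$ with $G$ $1$-Lipschitz satisfy (H1)--(H3) with a common constant $\Lambda$.

\begin{lemma}\label{lem:shell}
Let $G:\R^d\to[-1,1]$ be $1$-Lipschitz and equal to $1$ (respectively, to $-1$) outside a ball. Then \eqref{eq:HJeps} homogenizes for $H=G+V$, and $\ol H(0)\ge1$ (respectively, $\ol H(0)\le-1$).
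\end{lemma}

\begin{proof}
Condition (H4) holds with $e^\pm=q/|q|$, so Theorem \ref{thm:main} applies. By symmetry we only consider the first case. For fixed $\tau$ and $|q|$ large, \eqref{eq:basic} shows that $\partial_tw_q=\Delta w_q+1+V$ up to time $\tau$. Hence $\EE[w_q(\tau,0)]=\tau$, and \eqref{eq:sandwich} gives $\HL(q)\to1$ as $|q|\to+\infty$.

Fix $\nu<1$, choose $M>0$ with $\HL>\nu$ on $\partial B_M$, and let $\psi(x):=-M|x|$. Let $j_0,\rho_0$ be given by Lemma \ref{lem:forever} with $p=0$, and fix $\rho\ge\rho_0$ with $\P(\Omega_{j_0}(\sqrt\rho))>0$. Since $G+2\ge1$, Lemma \ref{lem:local} shows that, if $r$ is large and $V\equiv2$ in $B_{\rho+\kappa r}$, then
\[
S_r\psi\ge e^{r\Delta}\psi+r-1\ge\psi-M\sqrt{2dr}+r-1\ge\psi+\nu r\qquad\text{in }B_\rho .
\]
In each $\omega\in\Omega_{j_0}(\sqrt\rho)$, reset to $2$ the finitely many coordinates that affect $V$ in $B_{\rho+\kappa r}$. The resulting environments form a set of positive probability. They still satisfy the lower bounds in \eqref{eq:good}, because $V$ has increased. By Lemma \ref{lem:forever}, $\ol H(0)\ge\nu$.
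\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
We construct smooth functions $G_k:\R^d\to[-1,1]$, with $(1+|p|)|DG_k|\le1$, equal to $(-1)^k$ outside a ball $B_{M_k}$. Let $G_1\equiv-1$ and $M_1:=1$. Given $G_k$, let $w^k$ be the solution with Hamiltonian $G_k+V$ and zero datum. By Lemma \ref{lem:shell} there is $t_k\ge k$ with
\[
\P\big((-1)^kw^k(t_k,0)\le(1-1/k)\,t_k\big)\le2^{-k}.
\]
Let $G_{k+1}$ agree with $G_k$ on the ball of radius $M_k+\Lambda\sqrt{t_k}$, and then pass radially to the value $(-1)^{k+1}$. This can be done within the gradient bound, since $\int^{+\infty}ds/(1+s)$ diverges. Let $G:=\lim_kG_k$. By \eqref{eq:basic}, $|Dw^k|\le\Lambda\sqrt{t_k}$ up to time $t_k$. So on $[0,t_k]$ the function $w^k$ is also the solution for $G+V$. The Borel--Cantelli lemma gives the asserted oscillation along $\eps=1/t_k$.

For the last assertion we argue as in \cite{ES}. The function $F(p,s):=|s|\,G(p/|s|)$, extended by $0$ for $s=0$, is positively $1$-homogeneous and $3$-Lipschitz on $\R^{d+1}$. Hence, for $P\in\R^{d+1}$,
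\[
F(P)=\max_{|a|=1,\,|a'|\le1}\ \min_{|b|\le3,\,|b'|\le1}\big(b+(F(a)-b\cdot a+6)\,a'+6b'\big)\cdot P .
\]
Indeed, for $|P|=1$ it is optimal to take $a'=P=-b'$, and the right-hand side becomes $\max_a(F(a)-3|P-a|)=F(P)$. It remains to take $P=(p,1)$.
\end{proof}

\appendix

\section{Verification of condition (H4)}\label{app:ray}

To prove (H4), it suffices to fix $R$ and a sequence $(q_n)$ with $|q_n|\to+\infty$ and $|G(q_n)|\le R$, and to find suitable nonzero vectors $e^\pm$ for infinitely many $n$.

\begin{prop}\label{prop:finite}
The Hamiltonians of Theorem \ref{thm:games} satisfy (H1)--(H4).
\end{prop}

\begin{proof}
Conditions (H1)--(H3) are clear for $\Lambda$ large. Passing to a subsequence, we split the finite set of velocities into classes $\mathcal V_0,\mathcal V_+,\mathcal V_-$, according to whether $f\cdot q_n$ is bounded, tends to $+\infty$ or tends to $-\infty$. The projection of $q_n$ on the span of $\mathcal V_0$ is bounded. So its projection $e_n$ on the orthogonal complement satisfies $|e_n|\to+\infty$ and $f\cdot e_n\to\pm\infty$ for $f\in\mathcal V_\pm$.

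Let $p\in B_R(q_n)$, so that $|H(x,p,\omega)|<N:=R+\Lambda R+\Lambda+1$. Consider the numbers $f(a,b)\cdot(p+se_n)+\ell(x,a,b,\omega)$, for $s\ge0$. Those with $f\in\mathcal V_0$ do not depend on $s$. For $n$ large, those with $f\in\mathcal V_+$ are always larger than $N$, and those with $f\in\mathcal V_-$ are always smaller than $-N$. So their truncations to $[-N,N]$ do not depend on $s$. Truncation commutes with $\max$ and $\min$, hence $H(x,p+se_n,\omega)=H(x,p,\omega)$. We take $e^\pm=e_n$.
\end{proof}

\begin{prop}\label{prop:homogeneous}
Let $G_0$ be Lipschitz and positively $1$-homogeneous. Assume that, near each of its zeros other than the origin, $G_0$ is $C^1$ with $DG_0\ne0$. Then $G_0(p)+V(x,\omega)$ satisfies (H4) for every bounded $V$.
\end{prop}

\begin{proof}
We may assume that $q_n/|q_n|\to e$, so that $G_0(e)=0$. Let $\xi:=DG_0(e)$ and $e^\pm:=e\mp\delta\xi$, with $\delta>0$ small. For $p\in B_R(q_n)$ and $s\ge0$, the vector $y:=(p+se^+)/(|q_n|+s)$ has the form $e-\theta\delta\xi+o(1)$, uniformly as $n\to+\infty$, with $\theta\in[0,1]$. By Euler's identity,
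\[
\frac{d}{ds}G_0(p+se^+)=DG_0(y)\cdot e^+=G_0(y)+DG_0(y)\cdot(e^+-y)=-\delta|\xi|^2+o(\delta)+o(1).
\]
This is negative if we first take $\delta$ small and then $n$ large. The argument for $e^-$ is the same.
\end{proof}

\section{PDE results}\label{app:PDE}

We call a deterministic Hamiltonian \emph{admissible} if it is Lipschitz on $\R^d\times\R^d$, $\Lambda$-Lipschitz in $p$, and $|H(x,p)-H(y,p)|\le\Lambda$ for all $x,y,p$. For Lipschitz $g$, the equation $\partial_tu=\Delta u+H(x,Du)$ has a unique solution $u(t,\cdot)=S_tg$ whose gradient is bounded on bounded time intervals. It is obtained from Duhamel's formula by contraction, and it is classical for $t>0$ by the Schauder estimates. The difference $z$ of a subsolution and a supersolution satisfies $\partial_tz\le\Delta z+\Lambda|Dz|$. Hence the comparison principle holds among functions of at most linear growth, also when one of them is only locally $C^{1,1}$ in $x$ and satisfies its inequality almost everywhere. See \cite{Lie} for these facts.

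\begin{lemma}\label{lem:grad}
Let $H$ be admissible and let $g$ be $R$-Lipschitz. Then $S_tg$ is $(R+\Lambda\sqrt t)$-Lipschitz, and
\[
|S_{s+t}g-S_sg|\le R\sqrt{2dt}+\big(\|H(\cdot,0)\|_\infty+\Lambda R\big)t\qquad\text{for all }s,t\ge0 .
\]
\end{lemma}

\begin{proof}
For $s=0$ the displayed bound follows by comparison with $e^{t\Delta}g\pm(\|H(\cdot,0)\|_\infty+\Lambda R)t$. The general case follows because $S_s$ is a contraction for the uniform norm.

For the Lipschitz bound we double the variables, as in \cite{ACl,PP}. The function
\[
\theta(t,r):=\frac\Lambda2\int_0^t\operatorname{erf}\Big(\frac r{2\sqrt s}\Big)\,ds
\]
solves $\partial_t\theta=\partial^2_{rr}\theta+\Lambda/2$ for $r>0$, and $0\le\theta\le\Lambda r\sqrt t$. With $\langle x\rangle:=(1+|x|^2)^{1/2}$ and $\delta>0$, consider
\[
u(t,x)-u(t,y)-R|x-y|-2\theta\big(t,\tfrac12|x-y|\big)-\delta\big(\langle x\rangle+\langle y\rangle+(2d+2\Lambda+1)t\big).
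\]
By the first part, this function attains its maximum on $[0,T]\times\R^{2d}$. If the maximum is positive, then $t>0$ and $x\ne y$ there, and $|Du(t,x)-Du(t,y)|\le2\delta$. Take an orthonormal basis with $e_1$ parallel to $x-y$, and add the second order conditions in the directions $(e_1,-e_1)$ and $(e_i,e_i)$, $i\ge2$. We get $\Delta u(t,x)-\Delta u(t,y)\le2\partial_{rr}^2\theta+2d\delta$. The time derivative of our function is therefore at most
\[
2\partial^2_{rr}\theta+2d\delta+\Lambda+2\Lambda\delta-2\partial_t\theta-(2d+2\Lambda+1)\delta=-\delta,
\]
which is impossible. We conclude by letting $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:local}
There is $t_0=t_0(d,\Lambda)$ such that the following holds for $t\ge t_0$ and $\kappa=\sqrt d\,(\Lambda+2)$. Let $u_1,u_2$ be the solutions with admissible Hamiltonians $H_1,H_2$ and Lipschitz data $g_1,g_2$. Assume that $|H_1-H_2|\le\Lambda$ and that $g_1-g_2$ is $t^{20}$-Lipschitz. If $H_1=H_2$ on $B_{\kappa t}(x)\times\R^d$ and $g_1\le g_2$ on $B_{\kappa t}(x)$, then $u_1(t,x)\le u_2(t,x)+1$.
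\end{lemma}

\begin{proof}
The difference $z:=u_1-u_2$ satisfies $\partial_tz\le\Delta z+\Lambda|Dz|+\Lambda$ everywhere. Comparison with the heat flow, as above, gives $z\le Ct^{21}$ in the cylinder $[0,t]\times B_{\kappa t}(x)$. In this cylinder $\partial_tz\le\Delta z+\Lambda|Dz|$. The function
\[
(s,y)\mapsto Ct^{21}\sum_{i=1}^d\sum_\pm\exp\big(\pm(y_i-x_i)+(\Lambda+1)s-(\Lambda+2)t\big)
\]
satisfies the opposite inequality and dominates $z$ on the parabolic boundary. Hence $z(t,x)\le2dC\,t^{21}e^{-t}$, which is at most $1$ for $t$ large.
\end{proof}

\end{document}
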